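\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\def\G{\Gamma}
\def\g{\gamma}
\def\s{\sigma}
\def\k{\kappa}
\def\B{{\mathbb B}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\SU{{\rm SU}}
\def\fd{\longrightarrow}

\begin{document}

\title[Non-maximal Galois conjugates and Ax--Schanuel]{Non-maximal Galois conjugates of complex hyperbolic lattices and the Ax--Schanuel conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $M$ be a manifold cover of the non-arithmetic ball quotient of dimension 3 of Deligne and Mostow. Using the Higgs bundle of a Galois conjugate of the lattice, which is a non-maximal representation, we construct a dense family of algebraic curves in $M$ that lift into hyperplanes of the ball but lie in no proper totally geodesic subvariety. This disproves the Ax--Schanuel conjecture for non-arithmetic ball quotients, which has been regarded as a theorem. For uniform lattices in dimension 2, we prove that if the Toledo invariant of the conjugate is less than half the maximum, then the stabilizer of every rational complex geodesic is a Fuchsian group of the first kind, infinitely generated except for finitely many orbits of geodesics. This applies to one of the lattices of Deligne and Mostow.
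\end{abstract}

\maketitle

\section{Introduction}

Let $\G$ be a torsion-free lattice in $\SU(m,1)$, $m\geq 2$. Complex hyperbolic space $\B$ is the ball of negative lines for a Hermitian form $h$ of signature $(m,1)$, and $M=\G\backslash\B$ is a smooth quasi-projective variety~\cite{Mok1}. We are interested in the position of the algebraic subvarieties of $M$ relative to the linear sections of $\B$. A positive vector $v$ defines a hyperplane $H_v=\{x\in\B\,|\,x\perp v\}$, whose stabilizer in $\G$ will be denoted by $\G_v$. Let $\pi:\B\fd M$ be the projection. A {\em lift} of a closed irreducible subvariety $Z\subset M$ is an irreducible component of $\pi^{-1}(Z)$. We say that $Z$ is {\em totally geodesic} if it has positive dimension and its lifts are linear sections of $\B$.

When $\G$ is arithmetic, the following statements hold:

(1) if $\G$ meets the subgroup $\SU(v^\perp)$ in a Zariski dense subgroup, then $\G_v$ acts on $H_v$ with finite covolume;

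(2) an algebraic subvariety of positive dimension which has a lift inside a hyperplane is contained in a proper totally geodesic subvariety;

(3) (Ax--Schanuel) let $Y\subset\B\times M$ be an algebraic subvariety, $\Pi$ the graph of $\pi$, and $U$ an irreducible component of $Y\cap\Pi$ of positive dimension. If $\dim Y<\dim U+m$, then the projection of $U$ to $M$ is contained in a proper totally geodesic subvariety.

The first comes from the theorem of Borel and Harish-Chandra, and the third is due to Mok, Pila and Tsimerman~\cite{MPT}. Statement (2) is the case $Y=H_v\times Z$ of (3).

The non-arithmetic Ax--Schanuel conjecture asserts that (3) holds for every lattice. Mok~\cite{Mok2} proved the weaker Ax--Lindemann property for all lattices. Bakker and Tsimerman~\cite{BT} proved an Ax--Schanuel theorem for variations of Hodge structure, and Bl\'azquez-Sanz, Casale, Freitag and Nagloo~\cite{BCFN} proved one for flat connections. The exceptional subvarieties in these last two theorems are those with small monodromy. Baldi and Ullmo stated that on a ball quotient the special subvarieties of Hodge theory are totally geodesic~\cite[Theorem~1.3.2]{BU}, and deduced (3) and (1) for all lattices~\cite[Theorem~1.2.2, Corollary~1.3.3]{BU}. The conjecture has since been considered settled in the affirmative, and the first of these statements is quoted for instance in~\cite{HZ}. We shall see that the conjecture is false.

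Our setting resembles that of Koziarz and Maubon~\cite{KM}. They study a representation of $\G$ in a group of Hermitian type through a system of Hodge bundles. The Toledo invariant becomes the degree of one of these bundles, the Higgs field bounds this degree, and in case of equality the Higgs field is an isomorphism onto its image and the equivariant map is totally geodesic. We consider a representation for which equality fails, namely a Galois conjugate $\g\mapsto\g^\s$ of a non-arithmetic lattice. In the situation we consider, $\G$ is defined over a quartic CM field $\ell$, the conjugate again takes its values in $\SU(m,1)$, and it comes with an equivariant holomorphic map $f$ between two balls. Its Higgs field $df$ is generically an isomorphism but degenerates along a divisor. We then say that $\G$ {\em has a ramified conjugate} (Definition~\ref{def}). Because of the ramification, $f$ cannot preserve hyperplanes. On the other hand, for a rational vector $v$, the intersection $H_v\cap f^{-1}(H_{v^\s})$ is a Hodge locus, so that its components project to algebraic subvarieties of $M$. Our main result follows from these two facts.

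\begin{theo}\label{main}
Let $\G\subset\SU(3,1)$ be a torsion-free subgroup of finite index in the non-arithmetic lattice of Deligne and Mostow with weights $\frac1{12}(3,3,3,3,5,7)$. There is a family of closed irreducible algebraic curves $Z\subset M$, whose union is dense for the usual topology, such that each $Z$ has a lift inside a hyperplane and is contained in no proper totally geodesic subvariety of $M$.

In particular (2) and (3) fail for $\G$: the non-arithmetic Ax--Schanuel conjecture is false.
\end{theo}

The curves are components of Hodge loci, so they contradict~\cite[Theorem~1.3.2]{BU} as well as~\cite[Theorem~1.2.2]{BU}. They do not conflict with~\cite{Mok2}, \cite{BT} or~\cite{BCFN}. The other main result of~\cite{BU}, the finiteness of maximal totally geodesic subvarieties in a non-arithmetic ball quotient, is not in question: it has independent proofs in~\cite{BFMS} and~\cite{HZ}.

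In dimension 2 a curve inside a hyperplane fills it, so (2) is obvious. Here the conjugate representation affects the stabilizers $\G_v$ instead, and the size of its Toledo invariant matters. For a uniform lattice with a ramified conjugate, let $t$ be the Toledo invariant of the conjugate divided by the maximal one. Then $t<1$.

\begin{theo}\label{dim2}
Let $\G\subset\SU(2,1)$ be a non-arithmetic uniform lattice with a ramified conjugate, and assume that $t<1/2$. Then for every positive vector $v\in\ell^3$, the limit set of $\G_v$ is the whole circle $\partial H_v$. Except for finitely many $\G$-orbits of such complex geodesics $H_v$, the group $\G_v$ has infinite covolume and is not finitely generated.
\end{theo}

\begin{prop}\label{example}
A torsion-free subgroup of finite index $\G\subset\SU(2,1)$ of the Deligne--Mostow lattice with weights $\frac1{12}(4,4,5,5,6)$ is uniform and non-arithmetic, and has a ramified conjugate with $t\leq 5/13$.
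\end{prop}

Thus (1) fails for this lattice, and it fails for all rational complex geodesics outside finitely many orbits.

Several ingredients are borrowed. The map $f$ is the modular embedding of Cohen and Wolfart~\cite{CW}. Producing Hodge loci by rational approximation of a transverse intersection is a classical method, see~\cite{CP,KU}. Kappes and M\"oller~\cite{KaM} identified $t$ with a Lyapunov exponent and computed it for the Deligne--Mostow lattices. Theorem~\ref{dim2} is inspired by McMullen's use of a contracting Galois conjugate to produce infinitely generated Veech groups~\cite{Mc}, and its proof uses a subadditivity argument in the manner of~\cite{CE}.

The paper is organized as follows. Section~\ref{higgs} describes the Higgs bundle of the conjugate representation, the associated integral variation of Hodge structure, and the two examples. Section~\ref{three} contains the proof of Theorem~\ref{main}. Section~\ref{two} is devoted to Theorem~\ref{dim2} and Proposition~\ref{example}.

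\section{Galois conjugates, Higgs bundles and Hodge structures}\label{higgs}

\subsection{Lattices with a ramified conjugate}\hfill

Let $\ell\subset\C$ be a CM field of degree 4, let $k$ be its real quadratic subfield, and let $\s:\ell\fd\C$ be an embedding which is not the identity on $k$. Let $h$ be a Hermitian form on $\ell^{m+1}$, linear in the first variable, such that both $h$ and $h^\s$ have signature $(m,1)$. We call $\B$ and $\B^\s$ the corresponding balls of negative lines. The map $v\mapsto(v,v^\s)$ identifies $\ell^{m+1}\otimes_\Q\R$ with $\C^{m+1}\times\C^{m+1}$. In particular $\ell^{m+1}$ is dense in this product.

\begin{defi}\label{def}
A torsion-free lattice $\G$ of $\SU(h)\simeq\SU(m,1)$ {\em has a ramified conjugate} if

-- $\G\subset{\rm GL}(m+1,\ell)$, and $\G$ preserves a $\Z$-lattice $\Lambda\subset\ell^{m+1}$ of full rank;

-- there is a holomorphic map $f:\B\fd\B^\s$ with $f(\g x)=\g^\s f(x)$ for all $\g\in\G$, whose Jacobian determinant vanishes somewhere but not identically.
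\end{defi}

From now on $\G$ is such a lattice.

\subsection{The Higgs bundle of the conjugate and its Toledo invariant}\label{toledo}\hfill

The tautological line bundle of $\B$ descends to a line bundle $W$ on $M$, and $K_M\simeq W^{m+1}$. Pulling back by $f$ the tautological line bundle and the tautological quotient bundle of $\B^\s$, we obtain bundles $W^\s$ and $V^\s$ on $M$, of ranks 1 and $m$. The Higgs bundle of the conjugate representation is the system of Hodge bundles $W^\s\oplus V^\s$, with Higgs field
$$
\beta=df:W^\s\otimes T_M\fd V^\s.
$$
Since $\det V^\s\simeq(W^\s)^{-1}$, the determinant of $\beta$ is a section of $K_M\otimes(W^\s)^{-(m+1)}$. By assumption its divisor $R$ is effective and non-zero.

Assume that $M$ is compact, and compute degrees with respect to $c_1(W)$. As in~\cite{KM}, the Toledo invariants of the inclusion and of its conjugate are the same constant multiple of $\deg W$ and $\deg W^\s$. Hence
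\begin{equation}\label{defect}
t=\frac{\deg W^\s}{\deg W}=1-\frac{\deg R}{\deg K_M}<1.
\end{equation}
This is the Milnor--Wood inequality $\deg W^\s\leq\frac1{m+1}\deg\Omega^1_M$ of~\cite{C,KM}, with its defect made explicit.

\subsection{The integral variation of Hodge structure}\label{vhs}\hfill

For $x\in\B$, let $J_x$ be the complex structure on $\Lambda\otimes\R=\C^{m+1}\times\C^{m+1}$ which is multiplication by $i$ on $x\times f(x)$ and by $-i$ on $x^\perp\times f(x)^\perp$. It depends $\G$-equivariantly on $x$. Its $i$-eigenspace in $\Lambda\otimes\C$ is the sum of $x$, $f(x)$ and the complex conjugates of $x^\perp$ and $f(x)^\perp$. The Hermitian forms identify the last two spaces with the annihilators of $x$ and $f(x)$, so the eigenspace varies holomorphically with $x$.

Choose a totally imaginary $\alpha\in\ell$ with ${\rm Im}\,\alpha>0$ and ${\rm Im}\,\s(\alpha)>0$. The rational form $\psi={\rm Tr}_{\ell/\Q}(\alpha h)$ is alternating and invariant under $\G$ and $J_x$. Moreover $\psi(J_xu,u)>0$ for $u\neq0$, as one checks on each of the four orthogonal summands. Therefore $\Lambda$ defines a polarized integral variation of Hodge structure $\mathbb U$ of weight one on $M$.

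\subsection{The lattices of Deligne and Mostow}\label{dm}\hfill

We recall what we need from~\cite{DM}. Let $\ell=\Q(\zeta)$ with $\zeta=e^{2i\pi/12}$, and let $\s(\zeta)=\zeta^5$. Let $\mu_1,\dots,\mu_{m+3}$ be elements of $\frac1{12}\Z\cap(0,1)$ with sum 2, and let $Q$ be the moduli space of $m+3$ distinct ordered points $u_i$ on the projective line. An eigenspace of the first cohomology of the curves $y^{12}=\prod(u-u_i)^{12\mu_i}$ is a local system of rank $m+1$ on $Q$. It is defined over $\ell$, and carries an invariant lattice and an invariant Hermitian form. Let $\widetilde Q$ be the cover of $Q$ defined by its projective monodromy. We shall use three facts.

(a) The $(1,0)$-part of the eigenspace is a line, and up to sign the form is negative on this line and has signature $(m,1)$. The resulting map $w_\mu$ from $\widetilde Q$ to the ball is a local biholomorphism~\cite[\S\S2--3]{DM}.

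(b) Let $z$ be a local equation, at a general point, of the boundary divisor $D_{ij}$ where $u_i=u_j$. If $\mu_i+\mu_j\neq1$, then in suitable homogeneous coordinates
$$
w_\mu=[z^{1-\mu_i-\mu_j}a_0:a_1:\dots:a_m],
$$
where $a_0$ and $(a_1,\dots,a_m)$ are holomorphic and do not vanish~\cite[\S9]{DM}.

(c) Put $\k_{ij}=1-\mu_i-\mu_j$, and assume that $1/\k_{ij}$ is an integer whenever $\k_{ij}>0$. Then the monodromy group is a lattice, and $w_\mu$ identifies $\widetilde Q$ with the complement in $\B$ of a locally finite union of hyperplanes, the mirrors. The quotient of $\B$ is the space of $\mu$-stable configurations, and the quotient map is branched to order $1/\k_{ij}$ along $D_{ij}$ when $\k_{ij}>0$~\cite[\S\S10--11]{DM}.

The $\s$-conjugate local system is the one with weights $\nu_i$, the fractional parts of $5\mu_i$. Our two examples are
$$
\begin{array}{lll}
m=3:\quad & 12\mu=(3,3,3,3,5,7),\quad & 12\nu=(3,3,3,3,1,11),\\[2pt]
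m=2:\quad & 12\mu=(4,4,5,5,6),\quad & 12\nu=(8,8,1,1,6).
\end{array}
$$
In both cases $\mu$ satisfies the condition in (c), and the lattice is non-arithmetic~\cite[\S\S12, 14]{DM}. The important point is that the $\nu_i$ also have sum 2, so that (a) and (b) apply to $\nu$. After multiplying $h$ by an element of $k$, both $h$ and $h^\s$ have signature $(m,1)$. The determinants of the monodromy are roots of unity, so the monodromy group has torsion-free subgroups of finite index inside $\SU(h)$. Let $\G$ be one of them.

\begin{lemma}\label{ram}
In both examples $\G$ has a ramified conjugate. Let $i,j$ be such that $\k_{ij}>0$, and put $e=(1-\nu_i-\nu_j)/\k_{ij}$. Along the mirrors above $D_{ij}$, the Jacobian of $f$ vanishes to order at least $e-1$ if $e>0$, and at least $m|e|-1$ if $e<0$.
\end{lemma}

\begin{proof}
The projective monodromies for $\mu$ and $\nu$ are Galois conjugate, so they have the same kernel. Hence $w_\nu$ is defined on $\widetilde Q$, and $f=w_\nu\circ w_\mu^{-1}$ is an equivariant local biholomorphism from the complement of the mirrors to $\B^\s$. Being bounded, it extends holomorphically to $\B$. By the maximum principle the extension takes its values in $\B^\s$.

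The number $e$ is an integer, because $1-\nu_i-\nu_j\equiv5\k_{ij}$ modulo $\Z$. By (c), $y=z^{\k_{ij}}$ is a local equation of the mirror, and by (b) we have $f=[y^ea_0:a_1:\dots:a_m]$. If $e>0$, one affine coordinate of $f$ is divisible by $y^e$. If $e<0$, all $m$ affine coordinates are divisible by $y^{|e|}$. This gives the two bounds. Finally the Jacobian does vanish somewhere: $e=2$ for a pair of weights $(3,5)/12$ in the first example, and $e=5$ for the pair $(5,5)/12$ in the second.
\end{proof}

\section{The case $m\geq3$}\label{three}

In this section we prove the following statement, which together with Lemma~\ref{ram} gives Theorem~\ref{main}.

\begin{theo}\label{general}
Let $\G\subset\SU(m,1)$, $m\geq3$, be a lattice with a ramified conjugate. Every non-empty open subset of $M$ meets a closed irreducible algebraic subvariety $Z$ of codimension 2 which has a lift inside a hyperplane and is contained in no proper totally geodesic subvariety.
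\end{theo}

\subsection{Hodge loci}\hfill

Let $v\in\ell^{m+1}$ be such that $v$ and $v^\s$ are both positive, and set
$$
N_v=H_v\cap f^{-1}(H_{v^\s}).
$$

\begin{lemma}\label{hodge}
(i) Every irreducible component of $N_v$ is a lift of a closed irreducible algebraic subvariety of $M$.

(ii) If $N_v$ is not empty and $H_v$ is a lift of an algebraic subvariety of $M$, then $N_v=H_v$.
\end{lemma}

\begin{proof}
Let $\varpi$ be the $h$-orthogonal projection of $\ell^{m+1}$ onto $\ell v$. It is a rational endomorphism of $\Lambda\otimes\Q$, and it is a Hodge class of ${\rm End}\,\mathbb U$ at $x$ if and only if it commutes with $J_x$. This means that $v$ lies in $x$ or in $x^\perp$, and that $v^\s$ lies in $f(x)$ or in $f(x)^\perp$. Both vectors are positive, so the condition is $x\in N_v$.

By the theorem of Cattani, Deligne and Kaplan~\cite{CDK}, for a polarized integral variation of Hodge structure on a smooth algebraic variety, each component of the space of pairs formed by a point and a Hodge class at that point is algebraic and finite over the base. This gives (i).

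If $H_v$ is a lift of an algebraic subvariety $Y$, then $\G_v\backslash H_v$ is the normalization of $Y$, and so is a smooth connected quasi-projective variety. Over it $\varpi$ is a global flat section of ${\rm End}\,\mathbb U$. By the theorem of the fixed part~\cite[Theorem~7.22]{Sch}, such a section is a Hodge class everywhere as soon as it is one at some point. This gives (ii).
\end{proof}

\subsection{Curved intersections}\hfill

Choose affine coordinates in which $\B$ and $\B^\s$ are unit balls of $\C^m$. For vectors $a,b\in\C^{m+1}$, positive for $h$ and $h^\s$ respectively, consider the holomorphic functions on $\B$
$$
\lambda_a(x)=h\bigl((x,1),a\bigr),\qquad g_b(x)=h^\s\bigl((f(x),1),b\bigr).
$$
The first is affine, and $N_v=\{\lambda_v=g_{v^\s}=0\}$. We say that the triple $(x,a,b)$ is {\em curved} if

-- $\lambda_a$ and $g_b$ vanish at $x$ and have independent differentials there;

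-- there is a vector $\xi$ in the kernel of both differentials such that $g_b''(x)(\xi,\xi)\neq0$, where $g_b''$ is the complex Hessian.

In that case $\{\lambda_a=g_b=0\}$ is smooth of codimension 2 at $x$. It is not linear near $x$, because it does not contain the germ of the line through $x$ in the tangent direction $\xi$. By the implicit function theorem, for all $(a',b')$ close enough to $(a,b)$ there is a point $x'$ close to $x$ such that $(x',a',b')$ is curved.

The next lemma is where we use the degeneracy of the Higgs field.

\begin{lemma}\label{curved}
If $m\geq3$, every non-empty open set $\Omega\subset\B$ contains the point $x$ of some curved triple $(x,a,b)$.
\end{lemma}

\begin{proof}
Assume the contrary. Shrinking $\Omega$, we may suppose that $f$ is a biholomorphism from $\Omega$ onto its image. Then for every positive $b$, the differential of $g_b$ does not vanish along the hypersurface $S_b=\{g_b=0\}\cap\Omega$.

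Suppose that $g_b''(x)(\xi,\xi)\neq0$ for some $x\in S_b$ and $\xi\in T_xS_b$. Since $m\geq3$, infinitely many hyperplanes pass through $x$ and contain the direction $\xi$, and only one of them is tangent to $S_b$ at $x$. If $H_a$ is any other, then $(x,a,b)$ is curved, contrary to our assumption. So the second fundamental form of every $S_b$ vanishes, and $S_b$ is locally a hyperplane.

It follows that the inverse of $f_{|\Omega}$ sends germs of hyperplanes to germs of hyperplanes, hence germs of lines to germs of lines. By the local form of the fundamental theorem of projective geometry (see~\cite{Shi}), a holomorphic map with this property is the restriction of a projective transformation. By analytic continuation $f$ is projective on all of $\B$, so its Jacobian vanishes nowhere. This contradicts Definition~\ref{def}.
\end{proof}

\subsection{Proof of Theorem~\ref{general}}\hfill

Let $\Omega\subset\B$ be open and non-empty. Lemma~\ref{curved} gives a curved triple $(x_0,a,b)$ with $x_0\in\Omega$. Since $\ell^{m+1}$ is dense in $\C^{m+1}\times\C^{m+1}$, we can find $v\in\ell^{m+1}$ and $x\in\Omega$ such that $(x,v,v^\s)$ is curved. Let $\widetilde Z$ be the irreducible component of $N_v$ through $x$. It has codimension 2 and lies in $H_v$. By Lemma~\ref{hodge}(i), it is a lift of a closed irreducible algebraic subvariety $Z\subset M$.

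Assume that $Z$ is contained in a proper totally geodesic subvariety $Y$. Then $\widetilde Z$ lies in a lift of $Y$, which is a proper linear section of $\B$. Now $\widetilde Z$ has codimension 2 and is not linear, so the only proper linear section containing it is $H_v$. Thus $H_v$ is a lift of $Y$, and Lemma~\ref{hodge}(ii) gives $N_v=H_v$. This is impossible, since $N_v$ has codimension 2 at $x$. \hfill$\square$

\medskip

Let us check that these subvarieties violate (3). Take $Y=H_v\times Z$, of dimension $2m-3$. The graph $U$ of $\pi$ over $\widetilde Z$ is an irreducible component of $Y\cap\Pi$, of dimension $m-2>0$. We have $\dim Y<\dim U+m$, and $U$ projects onto $Z$.

The counterexample can also be confirmed without Lemmas~\ref{hodge}(ii) and~\ref{curved}. By~\cite{BFMS}, the proper totally geodesic subvarieties of the non-arithmetic threefold $M$ all lie in one proper closed algebraic subset. Approximating any transverse intersection $H_a\cap f^{-1}(H_b)$ away from this subset gives a curve as in Theorem~\ref{main}.

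\section{The case $m=2$}\label{two}

In this section $\G$ is a uniform lattice of $\SU(2,1)$ with a ramified conjugate. Both balls carry the metric of holomorphic sectional curvature $-4$, with distance $d$ and K\"ahler form $\omega$.

For a point $x$ of either ball, let $\|\cdot\|_x$ be the Hermitian norm on $\C^3$ obtained by changing the sign of the form on the line $x$. These norms are equivariant, and with our normalization
\begin{equation}\label{norms}
\|w\|_y\leq e^{d(x,y)}\,\|w\|_x.
\end{equation}

\subsection{The Toledo invariant as a rate of contraction}\hfill

Let $\phi_s$ be the geodesic flow on the unit tangent bundle $T^1M$, endowed with its Liouville probability measure. If $c$ is a geodesic of $\B$ whose initial vector projects to $\xi\in T^1M$, set
$$
\delta_s(\xi)=d\bigl(f(c(0)),f(c(s))\bigr).
$$
This is a continuous function on $T^1M$, and $\delta_{s+s'}\leq\delta_s+\delta_{s'}\circ\phi_s$.

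The following lemma is a form of the equality between Lyapunov exponent and degree proved in~\cite{KaM}.

\begin{lemma}\label{mean}
For all $s>0$, we have $\int_{T^1M}\delta_s\leq ts+\log2$.
\end{lemma}

\begin{proof}
Put $\varepsilon(\xi)=f^\star\omega(\xi,i\xi)$. The mean of $\varepsilon$ over $T^1M$ is $\int_Mf^\star\omega\wedge\omega\,/\int_M\omega^2$. This equals $t$, because $\omega$ and $f^\star\omega$ represent the same multiple of $c_1(W)$ and $c_1(W^\s)$.

For $x\in\B$, the function $u=\log\cosh d(f(x),f(\cdot))$ is smooth, vanishes at $x$, and satisfies $i\partial\bar\partial u=f^\star\omega$. Apply Green's formula to $u$ on the disc of radius $s$ and center $x$ in the complex geodesic tangent to $\xi$. We get
$$
\int_0^{2\pi}\log\cosh\delta_s(e^{i\theta}\xi)\,\frac{d\theta}{2\pi}
=\int_0^s\!\int_0^{2\pi}\varepsilon\bigl(\phi_r(e^{i\theta}\xi)\bigr)\,G_s(r)\,\frac{d\theta}{2\pi}\,dr,
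$$
with a kernel $G_s$ which does not depend on $f$. The same formula for the identity map shows that $\int_0^sG_s=\log\cosh s$. The Liouville measure is invariant under $\phi_r$ and under the rotations $e^{i\theta}$, so integrating over $\xi$ gives
$$
\int_{T^1M}\log\cosh\delta_s=t\log\cosh s\leq ts.
$$
It remains to note that $\delta_s\leq\log\cosh\delta_s+\log2$.
\end{proof}

We need a similar estimate along one given complex geodesic $H_v$. Identify $H_v$ with the upper half-plane, with metric $|dz|/(2\,{\rm Im}\,z)$, and put
$$
x_r(s)=r+ie^{-2s},\qquad r\in\R.
$$
Each $x_r$ is a unit speed geodesic. We call $\xi_r\in T^1M$ the projection of its initial vector.

\begin{lemma}\label{slow}
Assume that $\G_v$ has infinite covolume in $H_v$. Let $I\subset\R$ be a compact interval of positive length, and let $t'>t$. There are $\eta>0$ and arbitrarily large numbers $T$ such that $\{r\in I\,|\,\delta_T(\xi_r)\leq t'T\}$ has measure at least $\eta$.
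\end{lemma}

\begin{proof}
Let $G=\SU(2,1)$ and $H=\SU(v^\perp)\simeq\SU(1,1)$. By Ratner's theorem~\cite{Ra}, the closure of $\G H$ in $\G\backslash G$ is the orbit of a closed connected subgroup $L\supset H$ in which $\G\cap L$ is a lattice. A proper closed connected subgroup containing $H$ preserves $H_v$. Since $\G_v$ has infinite covolume, we must have $L=G$.

By Shah's theorem~\cite[Theorem~1.4]{Sh}, when an $H$-orbit is dense, the translates of an arc of expanding horocycle in this orbit by the powers of a hyperbolic element become equidistributed in $\G\backslash G$. Hence for every $s>0$,
$$
\frac1{|I|}\int_I\delta_s(\phi_{js}\xi_r)\,dr\ \fd\ \int_{T^1M}\delta_s\qquad\mbox{as the integer } j\to\infty.
$$
Choose $t_1\in(t,t')$, and then $s$ such that $ts+\log2<t_1s$. By Lemma~\ref{mean} and subadditivity, the mean of $\delta_T(\xi_r)$ over $I$ is at most $t_1T$ for every large multiple $T$ of $s$. Markov's inequality gives the result with $\eta=(1-t_1/t')|I|$.
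\end{proof}

\subsection{Counting integral vectors}\hfill

We fix a norm $|\cdot|$ on $\C^3$.

\begin{lemma}\label{count}
Let $c\in k$, $C>0$ and $\epsilon>0$. For $X\geq1$, the number of $w\in\Lambda$ such that $h(w,w)=c$, $|w|\leq C$ and $|w^\s|\leq CX$ is $O(X^{4+\epsilon})$.
\end{lemma}

\begin{proof}
Choose an orthogonal basis of $\ell^3$ in which the coordinates $w_1,w_2,w_3$ of the vectors of $\Lambda$ lie in the ring of integers $\mathcal O_\ell$. This ring is a lattice in $\C\times\C$. Since $|w_i|=O(1)$ and $|w_i^\s|=O(X)$, there are $O(X^4)$ choices for $(w_1,w_2)$.

The equation $h(w,w)=c$ then determines $c'=w_3\bar w_3$, whose norm is bounded by a power of $X$. If $c'=0$ then $w_3=0$. Otherwise the ideal $(w_3)$ is one of the $O(X^\epsilon)$ divisors of $(c')$. This ideal and $c'$ determine $w_3$ up to a unit $u$ with $u\bar u=1$, and in a CM field such a unit is a root of unity.
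\end{proof}

\subsection{Proof of Theorem~\ref{dim2}}\hfill

We may assume that $v\in\Lambda$. Suppose that the limit set of $\G_v$ is not the whole circle. Then $\G_v$ has infinite covolume. Being torsion-free, it acts freely and properly on the complement of its limit set in $H_v\cup\partial H_v$. Hence there is a compact interval $I\subset\R$ of positive length, with a neighborhood $P$ in $H_v\cup\partial H_v$, such that $\g P\cap P=\emptyset$ for all $\g\neq1$ in $\G_v$.

Let $F\subset\B$ be a compact set with $\G F=\B$, and let $\Delta$ be its diameter. Fix $t'\in(t,1/2)$ and let $T$ be one of the large numbers given by Lemma~\ref{slow}. We have
$$
\sinh d\bigl(x_r(T),x_{r'}(T)\bigr)=\tfrac12\,e^{2T}\,|r-r'|.
$$
So we can choose $r_1,\dots,r_n\in I$, with $n\geq c_0e^{2T}$ and $c_0>0$ independent of $T$, such that $\delta_T(\xi_{r_j})\leq t'T$ for all $j$ and the points $y_j=x_{r_j}(T)$ are at mutual distances greater than $\Delta$. If $T$ is large, the closed disc of radius $\Delta$ around each $y_j$ in $H_v$ is contained in $P$. Choose $\g_j\in\G$ such that $\g_jy_j\in F$, and put $w_j=\g_jv\in\Lambda$.

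The vectors $w_j$ are distinct. Indeed, if $w_i=w_j$, then $\g=\g_j^{-1}\g_i$ belongs to $\G_v$ and $d(\g y_i,y_j)\leq\Delta$. Thus $\g y_i\in P$, which forces $\g=1$, and then $i=j$.

On the other hand these vectors are small. We have $h(w_j,w_j)=h(v,v)$, and since $y_j\perp v$,
$$
\|w_j\|_{\g_jy_j}^2=\|v\|_{y_j}^2=h(v,v).
$$
By the equivariance of $f$ and~\eqref{norms},
$$
\|w_j^\s\|_{f(\g_jy_j)}=\|v^\s\|_{f(y_j)}\leq e^{t'T}\,\|v^\s\|_{f(x_{r_j}(0))}.
$$
The points $\g_jy_j$ and $x_{r_j}(0)$ stay in a fixed compact set. Therefore $|w_j|\leq C$ and $|w_j^\s|\leq Ce^{t'T}$, with $C$ independent of $T$. Lemma~\ref{count} now gives
$$
c_0\,e^{2T}\leq n=O\bigl(e^{(4+\epsilon)t'T}\bigr).
$$
Since $t'<1/2$, this is absurd for $\epsilon$ small and $T$ large. So the limit set of $\G_v$ is the whole circle.

If $\G_v$ has finite covolume, then $H_v$ is a lift of a totally geodesic curve. A non-arithmetic complex hyperbolic surface contains only finitely many such curves~\cite{BFMS}, and they account for finitely many $\G$-orbits of complex geodesics. For all other $v$, the group $\G_v$ has infinite covolume. It is then not finitely generated, because a finitely generated Fuchsian group of the first kind has finite covolume. \hfill$\square$

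\medskip

Such vectors $v$ exist, since the rational complex geodesics have dense union in $M$. An element of $\G_v$ multiplies $v$ by a unit $u$ of $\ell$ with $u\bar u=1$, that is, by a root of unity. Hence $\G\cap\SU(v^\perp)$ has finite index in $\G_v$. It is non-elementary, so it is Zariski dense in $\SU(v^\perp)$, and statement (1) of the introduction fails.

\subsection{Proof of Proposition~\ref{example}}\hfill

Let $12\mu=(4,4,5,5,6)$. All the $\k_{ij}$ are positive, so the space of stable configurations is the del Pezzo surface $S=\overline{\mathcal M}_{0,5}$, and $\G$ is uniform. By Paragraph~\ref{dm}, $\G$ is non-arithmetic and has a ramified conjugate. We estimate $t$ with~\eqref{defect}. Lemma~\ref{ram} gives the following lower bounds $\rho_{ij}$ for the multiplicity of $R$ along the curves above $D_{ij}$:
$$
\begin{array}{c|ccccc}
12(\mu_i,\mu_j) & (4,4) & (4,5) & (4,6) & (5,5) & (5,6)\\ \hline
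\mbox{number of pairs} & 1 & 4 & 2 & 1 & 2\\
12\,\k_{ij} & 4 & 3 & 2 & 2 & 1\\
12(1-\nu_i-\nu_j) & -4 & 3 & -2 & 10 & 5\\
\rho_{ij} & 1 & 0 & 1 & 4 & 4
\end{array}
$$

On $S$ we have $D_{ij}^2=-1$. Two distinct curves $D_{ij}$ and $D_{kl}$ meet once if the pairs of indices are disjoint, and do not meet otherwise. Numerically, $K_S=-\frac12\sum D_{ij}$. The finite map $p:M\fd S$ is branched to order $1/\k_{ij}$ along $D_{ij}$. Therefore $K_M=p^\star K'$, where
$$
K'=K_S+\sum(1-\k_{ij})D_{ij}=\sum\bigl(\tfrac12-\k_{ij}\bigr)D_{ij}.
$$
The sum of the $\k_{kl}$ over the three pairs disjoint from $\{i,j\}$ is $1-2\k_{ij}$, whence $K'\cdot D_{ij}=3\k_{ij}$. The reduced preimage of $D_{ij}$ is $\k_{ij}\,p^\star D_{ij}$, and $K_M$ is ample. We obtain
$$
\frac{K_M^2}{3\deg p}=\sum\bigl(\tfrac12-\k_{ij}\bigr)\k_{ij}=\frac{78}{144},
\qquad
\frac{R\cdot K_M}{3\deg p}\geq\sum\rho_{ij}\,\k_{ij}^2=\frac{48}{144}.
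$$
By~\eqref{defect}, $t\leq1-48/78=5/13$. \hfill$\square$

\begin{thebibliography}{BCFN}

\bibitem[BFMS]{BFMS} U. Bader, D. Fisher, N. Miller, M. Stover, {\em Arithmeticity, superrigidity and totally geodesic submanifolds of $\SU(1,n)$}, Invent. Math. 233 (2023).

\bibitem[BT]{BT} B. Bakker, J. Tsimerman, {\em The Ax--Schanuel conjecture for variations of Hodge structures}, Invent. Math. 217 (2019).

\bibitem[BU]{BU} G. Baldi, E. Ullmo, {\em Special subvarieties of non-arithmetic ball quotients and Hodge theory}, Ann. of Math. 197 (2023). Statements are numbered as in arXiv:2005.03524.

\bibitem[BCFN]{BCFN} D. Bl\'azquez-Sanz, G. Casale, J. Freitag, J. Nagloo, {\em A differential approach to Ax--Schanuel, I}, arXiv:2102.03384.

\bibitem[CDK]{CDK} E. Cattani, P. Deligne, A. Kaplan, {\em On the locus of Hodge classes}, J. Amer. Math. Soc. 8 (1995).

\bibitem[CE]{CE} J. Chaika, A. Eskin, {\em Every flat surface is Birkhoff and Oseledets generic in almost every direction}, J. Mod. Dyn. 9 (2015).

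\bibitem[CW]{CW} P. Cohen, J. Wolfart, {\em Fonctions hyperg\'eom\'etriques en plusieurs variables et espaces des modules de vari\'et\'es ab\'eliennes}, Ann. Sci. \'Ec. Norm. Sup. 26 (1993).

\bibitem[CP]{CP} E. Colombo, G. P. Pirola, {\em Some density results for curves with non-simple Jacobians}, Math. Ann. 288 (1990).

\bibitem[C]{C} K. Corlette, {\em Flat $G$-bundles with canonical metrics}, J. Differential Geom. 28 (1988).

\bibitem[DM]{DM} P. Deligne, G. D. Mostow, {\em Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES 63 (1986).

\bibitem[HZ]{HZ} T. Hu, R. Zhang, {\em Quantitative finiteness for maximal complex totally geodesic submanifolds of non-arithmetic ball quotients}, arXiv:2611.03514.

\bibitem[KaM]{KaM} A. Kappes, M. M\"oller, {\em Lyapunov spectrum of ball quotients with an application to commensurability questions}, Duke Math. J. 165 (2016).

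\bibitem[KU]{KU} N. Khelifa, D. Urbanik, {\em Existence and density of typical Hodge loci}, arXiv:2303.16179.

\bibitem[KM]{KM} V. Koziarz, J. Maubon, {\em Representations of complex hyperbolic lattices into rank 2 classical Lie groups of Hermitian type}, Geom. Dedicata 137 (2008).

\bibitem[Mc]{Mc} C. McMullen, {\em Teichm\"uller geodesics of infinite complexity}, Acta Math. 191 (2003).

\bibitem[Mo1]{Mok1} N. Mok, {\em Projective algebraicity of minimal compactifications of complex-hyperbolic space forms of finite volume}, in Perspectives in analysis, geometry, and topology, Progr. Math. 296, Birkh\"auser (2012).

\bibitem[Mo2]{Mok2} N. Mok, {\em Zariski closures of images of algebraic subsets under the uniformization map on finite-volume quotients of the complex unit ball}, Compos. Math. 155 (2019).

\bibitem[MPT]{MPT} N. Mok, J. Pila, J. Tsimerman, {\em Ax--Schanuel for Shimura varieties}, Ann. of Math. 189 (2019).

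\bibitem[R]{Ra} M. Ratner, {\em Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. 63 (1991).

\bibitem[Sc]{Sch} W. Schmid, {\em Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).

\bibitem[Sha]{Sh} N. Shah, {\em Limit distributions of expanding translates of certain orbits on homogeneous spaces}, Proc. Indian Acad. Sci. Math. Sci. 106 (1996).

\bibitem[Shi]{Shi} B. Shiffman, {\em Synthetic projective geometry and Poincar\'e's theorem on automorphisms of the ball}, Enseign. Math. 41 (1995).

\end{thebibliography}

\end{document}
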